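\documentclass[a4paper,11pt]{article}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
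\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem{question}[defn]{Question}
\newtheorem{problem}[defn]{Problem}

\title{Free $(\Z/p)^n$-complexes, vector bundles and tensor powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We bound from below the total dimension of the homology of a non-acyclic perfect chain complex over $\F_p[(\Z/p)^n]$. The sharp bound $2^n$ is proved for $n=3$ and all primes, and for $n=4$ and $p\geq 7$. For every $n\geq 3$ we raise the known bound at odd primes from $n+1$ to $2n+2$, and for each fixed prime we obtain a bound that is exponential in $n$. The argument for $n=4$ also proves Halperin's toral rank conjecture for tori of rank four.

\paragraph{Mathematics Subject Classification 2020.}
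Primary: 55M35, 13D02. Secondary: 20J06, 55N91.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and let $G=(\Z/p)^n$. A chain complex over the group ring $\F_p[G]$ is \emph{perfect} if it is bounded and its terms are finitely generated free modules. We write $h(C)$ for the sum of the dimensions of the homology groups of such a complex $C$.

\begin{problem}\label{problem}
How small can $h(C)$ be if $C$ is perfect and not acyclic?
\end{problem}

The translation action of $G$ on the torus $(S^1)^n$ gives an example with $h(C)=2^n$. For a long time this was expected to be the minimum.

\begin{conj}\label{conj}
Every non-acyclic perfect chain complex $C$ over $\F_p[G]$ satisfies $h(C)\geq 2^n$.
\end{conj}

For the cellular chains of a finite free $G$-CW complex, this is Carlsson's conjecture \cite{carlsson86}. VandeBogert \cite{vandebogert} recently proved Conjecture \ref{conj} for $p=2$. At odd primes it is true for $n\leq 2$ and, by work of Iyengar and Walker \cite{iyengarwalker}, false for $n\geq 8$. The general bound available for perfect complexes at odd primes is $h(C)\geq n+1$; see \cite{alldaypuppe,abim}.

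The main theorem of Heller and Stephan \cite{hellerstephan} states that $h(C)\geq 2\ell_n/p$, where $\ell_n$ is the least size of a $p$-nilpotent matrix of polynomials of a certain kind. They evaluate this bound for $n\leq 2$ and ask the following.

\begin{question}[\cite{hellerstephan}]\label{question}
Let $p$ be odd. Is there a better bound than $n+1$? Is Conjecture \ref{conj} true in the range $3\leq n\leq 7$?
\end{question}

Our first result answers the first question for every $p$ and every $n\geq3$. It answers the second for $n=3$ and, apart from two primes, for $n=4$.

\begin{thm}[Theorem \ref{thm:lineartext} for $\F_p$]\label{thm:linear}
Let $n\geq 3$ and let $C$ be a non-acyclic perfect chain complex over $\F_p[G]$. Then
\begin{enumerate}[a)]
\item $h(C)\geq 2n+2$,
\item $h(C)\geq \min\{2p+2,\,3n-1\}$, and
\item $h(C)\geq \min\{2p+2,\,16\}$ if $n=4$.
\end{enumerate}
In particular, Conjecture \ref{conj} and Carlsson's conjecture hold for $n=3$ and all $p$, and for $n=4$ and $p\geq 7$.
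\end{thm}

Our second result shows that for each prime the minimum in Problem \ref{problem} grows exponentially with $n$, despite the counterexamples. Let $c_m(h)$ be the coefficient of $t^m$ in $\bigl((1+t)/(1-t)\bigr)^h$. It counts the points $(a_1,\ldots,a_h)\in\Z^h$ with $\sum_i|a_i|=m$.

\begin{thm}[Theorem \ref{thm:exptext} for $\F_p$]\label{thm:exp}
Let $C$ be a non-acyclic perfect chain complex over $\F_p[G]$ and let $h=h(C)$. Then
\[
c_{p-1}(h)\geq 2p^n.
\]
Consequently
\[
h\geq p^{n/(p-1)}\qquad\text{and}\qquad h>\frac{p}{2e}\,p^{n/(p-1)}-\frac p2 .
\]
\end{thm}

For $p=2$, $3$ and $5$, the main inequality reads $h\geq 2^n$, $h^2\geq 3^n$ and $h^4+2h^2\geq 3\cdot 5^n$, respectively.

The proof of Theorem \ref{thm:linear} has three steps.
\begin{enumerate}
\item We bound the rank of certain $\Z/2$-graded complexes over a regular local ring by studying their cycles as vector bundles on the punctured spectrum.
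\item We attach to $C$ two commuting triangular matrices $A$ and $B$ of size $h(C)$ with $A^2=-B^p$. They assemble into a $\Z/2$-graded complex of rank $2h(C)$.
\item If $h(C)\leq 2p$, we show that $A$ alone defines a complex to which the first step applies. This halves the rank.
\end{enumerate}

The first step works in any characteristic. It therefore also bears on Halperin's toral rank conjecture \cite{halperin}, which predicts the bound $2^n$ for almost free actions of the torus $T=(S^1)^n$.

\begin{thm}[Corollary \ref{cor:torus}]\label{thm:torus}
Let $n\geq 3$ and let $X$ be a non-empty finite $T$-CW complex with finite isotropy groups. Then $\dim_\Q H^\bullet(X;\Q)\geq 3n-1$. If $n=4$, then $\dim_\Q H^\bullet(X;\Q)\geq 16$.
\end{thm}

These results do not settle Question \ref{question} completely. For $n=4$ and $p=3,5$ we only reach $h(C)\geq 10$ and $h(C)\geq 12$, and the cases $5\leq n\leq 7$ remain open. We also do not know whether there is a bound $c^n$ with $c>1$ independent of $p$.

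\subsection*{Related work}
Walker \cite{walker} introduced the strategy of bounding a rank by estimating the homology of a tensor square from both sides. VandeBogert \cite{vandebogert} obtained the lower estimate in characteristic $2$ from a Tate construction. In the introduction of that paper he announces joint work with Walker proving $h^{p-1}\geq p^n$, at every prime, for the homology of a non-empty finite simplicial set with a free $G$-action. The exponent in Theorem \ref{thm:exp} and the idea of using cyclic powers are thus not new. What we add is that the bound holds for all perfect complexes, and a sharper inequality coming from the full symmetric group. For $p\geq 5$ it improves on the announced one for spaces too.

The toral rank conjecture was known for $n\leq 3$; see \cite{alldaypuppe}. To our knowledge the best general bound was Amann's $2(n+\lfloor n/3\rfloor)$ from \cite{amann}, which Theorem \ref{thm:torus} improves for every $n\geq 4$. Ustinovskii \cite{ustinovskii} proved the conjecture for $n\leq 5$ when the orbit space is formal. An earlier version of that paper treated $n\leq4$ without this hypothesis but relied on an incorrect lemma; see the introduction of \cite{amann}.

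The complexes in section \ref{sec:periodic} are $\Z/2$-graded versions of the square-zero matrices of Carlsson \cite{carlsson87} and of the differential modules with a free flag of Avramov, Buchweitz and Iyengar \cite{abi}. Both papers prove rank inequalities for these objects. Vector bundles on a punctured spectrum were studied by Horrocks \cite{horrocks}, and Lemma \ref{lem:reduced} is in the spirit of the rank bounds of Evans and Griffith \cite{evansgriffith}.

The operator $\sum_i x_iy_i$ in section \ref{sec:reduction} comes from Carlson's rank varieties \cite{carlson} and also underlies the functor $\beta$ of \cite{hellerstephan}. We combine it with matrix factorizations \cite{eisenbud} and a standard perturbation argument, in place of $p$-DG modules.

\subsection*{Outline}
Section \ref{sec:periodic} contains the rank bounds for $\Z/2$-graded complexes and the proof of Theorem \ref{thm:torus}. In section \ref{sec:reduction} we construct the matrices $A$ and $B$ and deduce Theorem \ref{thm:linear}. Theorem \ref{thm:exp} is proved in section \ref{sec:powers}, which can be read independently.

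\section{Periodic complexes and vector bundles}\label{sec:periodic}

In this section $k$ is a field of any characteristic and $n\geq 3$. Let $S$ be the localization of $k[x_1,\ldots,x_n]$ at $(x_1,\ldots,x_n)$, with maximal ideal $\fm$. Let $U=\Spec S\setminus\{\fm\}$, with structure sheaf $\cO$. The residue field at a prime $\fp$ is denoted by $\kappa(\fp)$, and $H^i(\cV)$ stands for $H^i(U,\cV)$.

\subsection{Definitions and basic properties}

We use the following standard facts about $U$; see \cite{horrocks} and \cite[Section 3.5]{brunsherzog}. We have
\begin{equation}\label{eq:cohO}
H^0(\cO)=S\qquad\text{and}\qquad H^i(\cO)=0\quad\text{for } 0<i<n-1.
\end{equation}
For the cover of $U$ by the open sets $x_a\neq 0$, the \v{C}ech cocycle $(x_1\cdots x_n)^{-1}$ represents a non-zero class in $H^{n-1}(\cO)$. Every line bundle on $U$ is trivial because $S$ is factorial.

\begin{lem}\label{lem:duality}
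Let $n=4$ and let $\cV$ be a vector bundle of rank two on $U$. Then $H^1(\cV)$ and $H^2(\cV)$ have the same finite length.
\end{lem}
\begin{proof}
Let $M$ be a finitely generated $S$-module that restricts to $\cV$. By local duality, $H^2(\cV)\cong H^3_\fm(M)$ is the Matlis dual of the finite length module $\Ext^1_S(M,S)$. As $S$ has depth $4$, restriction to $U$ identifies $\Ext^1_S(M,S)$ with $H^1(\cV^*)$. Finally $\cV^*\cong\cV$, since $\Lambda^2\cV$ is trivial.
\end{proof}

A \emph{periodic complex} is a $\Z/2$-graded, finitely generated free $S$-module $F=F_0\oplus F_1$ with an odd endomorphism $d$ such that $d^2=0$. Its homology modules are $H_0(F)$ and $H_1(F)$.

\begin{lem}\label{lem:fibers}
For a periodic complex $F$ and a prime $\fp$, the following are equivalent: $F_\fp$ is exact; $F_\fp$ is contractible; $F\otimes_S\kappa(\fp)$ is exact.
\end{lem}
\begin{proof}
If $F_\fp$ is exact, its cycles are syzygies of arbitrarily high order over the regular ring $S_\fp$. Hence they are free and $F_\fp$ is contractible. Contractibility passes to $F\otimes_S\kappa(\fp)$. If $F\otimes_S\kappa(\fp)$ is exact and non-zero, then some entry of $d$ is a unit in $S_\fp$. We can then split off a contractible summand of rank two from $F_\fp$ and conclude by induction that $F_\fp$ is exact.
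\end{proof}

\begin{defn}\label{def:admissible}
An \emph{admissible complex} is a non-zero periodic complex $F$ with a homogeneous basis $v_1,\ldots,v_r$ such that
\begin{enumerate}[i)]
\item the matrix of $d$ is strictly upper triangular,
\item its entries lie in $\fm$, and
\item $F_\fp$ is exact for all $\fp\in U$.
\end{enumerate}
The basis element $v_j$ is \emph{initial} if the $j$th column of $d$ is zero, and \emph{terminal} if the $j$th row of $d$ is zero.
\end{defn}

Thus $v_1$ is always initial and $v_r$ is always terminal. Let $\cZ_i$ be the kernel of $d\colon F_i\to F_{i+1}$, regarded as a sheaf on $U$. By Lemma \ref{lem:fibers} it is a vector bundle, and there are exact sequences
\begin{equation}\label{eq:cycles}
0\longrightarrow \cZ_{i+1}\longrightarrow F_{i+1}\otimes_S\cO\stackrel{d}{\longrightarrow}\cZ_i\longrightarrow 0,\qquad i\in\Z/2.
\end{equation}
Setting $z_i=\rank\cZ_i$, we get
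\begin{equation}\label{eq:rank}
\rank F_0=\rank F_1=z_0+z_1.
\end{equation}

The dual $F^*$, with the dual basis in reverse order, is again admissible. Dualizing exchanges initial and terminal elements, and the bundle of cycles in $F_{i+1}^*$ is $\cZ_i^*$ by \eqref{eq:cycles}.

\subsection{Free summands and reduced rank}

Let $F$ be an admissible complex. Each initial or terminal element contributes a free summand to one of the two bundles of cycles, and forces the other one to have a large non-free part.

\begin{lem}\label{lem:free}
The initial elements of $F_i$, together with the elements $dw$ for the terminal elements $w$ of $F_{i+1}$, form a basis of a free direct summand of $\cZ_i$.
\end{lem}
\begin{proof}
These sections define a map $\cO^s\oplus\cO^t\to\cZ_i$. We construct a map in the other direction. For an initial element, restrict its coordinate function from $F_i$ to $\cZ_i$. The coordinate function of a terminal element of $F_{i+1}$ vanishes on boundaries, hence on $\cZ_{i+1}$, so it induces a map $\cZ_i\to\cO$ by \eqref{eq:cycles}. The composite $\cO^s\oplus\cO^t\to\cZ_i\to\cO^s\oplus\cO^t$ is a matrix over $H^0(\cO)=S$ of the form
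\[
\begin{pmatrix}1&\varphi\\ \psi&1\end{pmatrix}.
\]
The entries of $\varphi$ are entries of $d$ and lie in $\fm$. Therefore the composite is invertible.
\end{proof}

The \emph{reduced rank} of a vector bundle $\cV$ is the least rank of a bundle $\cN$ such that $\cV\cong\cO^m\oplus\cN$ for some $m$. It is the same for $\cV$ and $\cV^*$.

\begin{lem}\label{lem:reduced}
If $F_{i+1}$ contains an initial element, or if $F_i$ contains a terminal element, then the reduced rank of $\cZ_i$ is at least $n-1$.
\end{lem}
\begin{proof}
The second case is the first case for $F^*$. So let $v\in F_{i+1}$ be initial, with coordinate function $\lambda\colon F_{i+1}\to S$. Since $\lambda d$ takes values in $\fm$, it factors as $x\mu$, where $\mu\colon F_i\to S^n$ and $x=(x_1,\ldots,x_n)\colon S^n\to S$. Let $\Omega$ be the kernel of $x$ on $U$. We obtain a map of exact sequences
\[
\xymatrix{
0\ar[r]&\cZ_i\ar[r]\ar[d]^{\mu}&F_i\otimes_S\cO\ar[r]^-{d}\ar[d]^{\mu}&\cZ_{i+1}\ar[r]\ar[d]^{\lambda}&0\\
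0\ar[r]&\Omega\ar[r]&\cO^n\ar[r]^-{x}&\cO\ar[r]&0.}
\]
Let $c\in H^1(\cZ_i)$ and $\varepsilon\in H^1(\Omega)$ be the images of $v$ and $1$ under the connecting maps. Then $\mu_*c=\varepsilon$.

For any bundle $\cV$, the cup product followed by the exterior product assigns to a class in $H^1(\cV)$ its $(n-1)$st power in $H^{n-1}(\Lambda^{n-1}\cV)$, naturally in $\cV$. We claim that $\varepsilon^{n-1}\neq 0$. Let $e_1,\ldots,e_n$ be the basis of $S^n$ and put $f_a=e_a/x_a$. The class $\varepsilon$ is represented by the \v{C}ech cocycle $(f_b-f_a)_{a<b}$. Hence $\varepsilon^{n-1}$ is represented by
\[
(f_2-f_1)\wedge\cdots\wedge(f_n-f_{n-1})
=\frac{1}{x_1\cdots x_n}\sum_{a=1}^n(-1)^{a-1}x_a\,e_1\wedge\cdots\wedge\widehat{e_a}\wedge\cdots\wedge e_n .
\]
The sum is a nowhere vanishing section of the line bundle $\Lambda^{n-1}\Omega$. In the resulting trivialization, $\varepsilon^{n-1}$ is the class of $(x_1\cdots x_n)^{-1}$. This proves the claim.

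Now let $\cZ_i=\cO^m\oplus\cN$. Since $H^1(\cO)=0$, the class $c$ lies in $H^1(\cN)$. Its power $c^{n-1}\in H^{n-1}(\Lambda^{n-1}\cN)$ maps to $\varepsilon^{n-1}$, so $\Lambda^{n-1}\cN\neq0$.
\end{proof}

\subsection{Rank bounds}

We need a theorem of Bruns \cite{bruns}: if the $(t+1)$-minors of an $a\times b$-matrix over a noetherian ring vanish and the $t$-minors generate a proper ideal, then that ideal has height at most $a+b-2t+1$. It is used only for part b) below.

\begin{thm}\label{thm:periodic}
Let $F$ be an admissible complex.
\begin{enumerate}[a)]
\item If each of $F_0$ and $F_1$ contains both an initial and a terminal element, then $\rank F\geq 4n+4$.
\item In general, $\rank F\geq 3n-1$.
\item If $n=4$, then $\rank F\geq 16$.
\end{enumerate}
\end{thm}
\begin{proof}
In case a), each $\cZ_i$ has a free summand of rank two by Lemma \ref{lem:free}, and its complement has rank at least $n-1$ by Lemma \ref{lem:reduced}. So $z_0,z_1\geq n+1$, and \eqref{eq:rank} gives the claim.

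For b) and c) we may assume that $v_1\in F_0$. If also $v_r\in F_0$, the same two lemmas show that each $\cZ_i$ has a free summand of rank one and reduced rank at least $n-1$. Then $\rank F\geq 4n$, which implies both claims. From now on let $v_r\in F_1$. The two lemmas give
\begin{equation}\label{eq:splitting}
z_1\geq n-1\qquad\text{and}\qquad \cZ_0=\cO v_1\oplus\cO\,dv_r\oplus\cN
\end{equation}
for some vector bundle $\cN$.

To prove b), delete the zero column $v_1$ and the zero row $v_r$ from the matrix of $d\colon F_0\to F_1$. What remains is a square matrix of size $z_0+z_1-1$ with entries in $\fm$. It has rank $z_1$ at every point of $U$, so its $z_1$-minors generate an $\fm$-primary ideal and its larger minors vanish. The theorem of Bruns yields $n\leq 2z_0-1$. Hence $\rank F=2z_0+2z_1\geq (n+1)+2(n-1)=3n-1$.

To prove c), let $n=4$ and suppose that $z_0+z_1\leq 7$. The two sequences \eqref{eq:cycles} and the vanishing \eqref{eq:cohO} give
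\begin{equation}\label{eq:H2N}
H_0(F)\cong H^1(\cZ_1)\cong H^2(\cZ_0)\cong H^2(\cN).
\end{equation}
The class $[v_1]\in H_0(F)$ is non-zero because $dF\subset\fm F$. So $\cZ_0$ and $\cN$ are not free, and in particular $\rank\cN\geq2$. By \eqref{eq:splitting} we must have
\[
z_1=3,\qquad z_0=4,\qquad \rank\cN=2,\qquad r=14.
\]

We claim that $v_1$ is the only initial element. An initial element in $F_1$ would split a free summand off $\cZ_1$, contrary to Lemma \ref{lem:reduced}. A second initial element in $F_0$ would split $\cO^3$ off $\cZ_0$. The complement would be a line bundle, so $\cZ_0$ would be free.

It follows that $dv_2=fv_1$ with $f\neq0$, and so $v_2\in F_1$. If $v_3$ were in $F_0$, we would have $dv_3=gv_2$ with $g\neq 0$, contradicting $d^2=0$. So $v_3\in F_1$ and $dv_3\in Sv_1$. The surjection $F_1\otimes_S\cO\to\cZ_0\to\cN$ therefore kills three of the seven basis elements of $F_1$, namely $v_2$, $v_3$ and $v_r$. The other four give an exact sequence
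\[
0\longrightarrow\cN'\longrightarrow\cO^4\longrightarrow\cN\longrightarrow0
\]
in which $\cN'$ is again a bundle of rank two. Its cohomology sequence shows that
\[
H^1(\cN')\cong H^0(\cZ_0)/(Sv_1+dF_1)=H_0(F)/S[v_1]\qquad\text{and}\qquad H^2(\cN')\cong H^1(\cN).
\]
Applying Lemma \ref{lem:duality} to $\cN'$ and to $\cN$, and then using \eqref{eq:H2N}, we find
\[
\len\bigl(H_0(F)/S[v_1]\bigr)=\len H^2(\cN')=\len H^1(\cN)=\len H_0(F)<\infty.
\]
This contradicts $[v_1]\neq0$.
\end{proof}

Theorem \ref{thm:torus} is a direct consequence.

\begin{cor}\label{cor:torus}
Let $T=(S^1)^n$ with $n\geq 3$, and let $X$ be a non-empty finite $T$-CW complex with finite isotropy groups. Then $\dim_\Q H^\bullet(X;\Q)\geq3n-1$. If $n=4$, then $\dim_\Q H^\bullet(X;\Q)\geq16$.
\end{cor}
\begin{proof}
The minimal Hirsch--Brown model \cite{alldaypuppe} is a DG module over $\Q[x_1,\ldots,x_n]$, where $\deg x_i=2$. Its underlying module is $\Q[x_1,\ldots,x_n]\otimes H^\bullet(X;\Q)$, its differential has degree one and entries in $(x_1,\ldots,x_n)$, and its cohomology is $H_T^\bullet(X;\Q)$. As the isotropy groups are finite, this cohomology is $H^\bullet(X/T;\Q)$. It is graded and finite dimensional, hence supported at the origin.

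Order a homogeneous basis of $H^\bullet(X;\Q)$ by increasing degree. The non-zero entries of the differential have degree at least two, so its matrix is strictly upper triangular. After localizing at the origin and reducing the grading modulo $2$, we obtain an admissible complex of rank $\dim_\Q H^\bullet(X;\Q)$. Now apply Theorem \ref{thm:periodic}.
\end{proof}

\section{From perfect complexes to periodic complexes}\label{sec:reduction}

In this section we prove Theorem \ref{thm:linear}. We keep the notation of section \ref{sec:periodic} and assume that $k$ has characteristic $p$. Let $C$ be a non-acyclic perfect chain complex over $k[G]$, where $G=(\Z/p)^n$ and $n\geq 3$. Put $h=h(C)=\dim_kH_\bullet(C)$.

\subsection{A pair of commuting matrices}

Write $k[G]=k[y_1,\ldots,y_n]/(y_1^p,\ldots,y_n^p)$, where the elements $1+y_i$ form a basis of $G$, and set
\[
y=x_1y_1+\cdots+x_ny_n\in S[G].
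\]
Then $y^p=0$. Choose a homogeneous basis $v_1,\ldots,v_h$ of $H=H_\bullet(C)$, ordered by decreasing degree. Since the $y_i$ are commuting nilpotent operators, we can choose it within each degree so that they all act by strictly upper triangular matrices. Let $M=H\otimes_kS$, graded by the parity of the degree.

\begin{prop}\label{prop:pair}
There are an odd endomorphism $A$ and an even endomorphism $B$ of $M$ such that
\begin{enumerate}[i)]
\item $A$ and $B$ are strictly upper triangular with entries in $\fm$,
\item $AB=BA$ and $A^2=-B^p$, and
\item the square-zero endomorphism
\[
E=\begin{pmatrix}-A&B^{p-1}\\ B&A\end{pmatrix}
\]
of $M\oplus M$ is exact at every $\fp\in U$.
\end{enumerate}
\end{prop}

Here and in the proof, the parity of the second summand is reversed, so that $E$ is odd.

\begin{proof}
Let $z$ be a new variable and let $Q$ be the sum of two copies of $C\otimes_kS[z]$. Consider the endomorphism $D=\tilde d+\delta$ of $Q$, where
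\[
\tilde d=\begin{pmatrix}-d&0\\0&d\end{pmatrix},\qquad
\delta=\begin{pmatrix}0&(y-z)^{p-1}\\ y-z&0\end{pmatrix}.
\]
The two summands anticommute, so $D^2=(y-z)^p=-z^p$.

The periodic complex $Q/zQ$ is exact at every $\fp\in U$. Indeed, some $x_i$ is a unit in $S_\fp$. Using $y$ as a generator in place of $y_i$ shows that $S_\fp[G]$ is free over $S_\fp[y]/(y^p)$. Thus $\ker y=y^{p-1}S_\fp[G]$ and $\ker y^{p-1}=yS_\fp[G]$. This proves exactness if $C$ is concentrated in one degree, and the general case follows by filtering $C$ by degree.

Next we pass from $C$ to its homology. Choose a decomposition $C=H\oplus L\oplus dL$ of graded vector spaces with $H\oplus dL=\ker d$. It induces a decomposition $Q=Q_H\oplus Q_L\oplus\tilde dQ_L$. Let $\pi$ be the projection onto $Q_H$. Let $\eta$ be the endomorphism that vanishes on $Q_H\oplus Q_L$ and sends $\tilde dl$ to $l$ for $l\in Q_L$. The map $\delta\eta$ raises the degree in $C$, so it is nilpotent. The automorphism $1+\delta\eta$ fixes $Q_H\oplus Q_L$ and sends $\tilde dl$ to $Dl$. Hence
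\[
Q=Q_H\oplus Q',\qquad\text{where } Q'=Q_L\oplus DQ_L.
\]
The submodule $Q'$ is stable under $D$, and $Q'/zQ'$ is contractible. The endomorphism induced by $D$ on $Q/Q'\cong Q_H$ is
\begin{equation}\label{eq:transfer}
D_H=\pi(1+\delta\eta)^{-1}\delta=\sum_{m\geq0}(-1)^m\pi(\delta\eta)^m\delta.
\end{equation}
It satisfies $D_H^2=-z^p$, and modulo $z$ it is exact at every $\fp\in U$.

Write $Q_H=P\oplus P$ with $P=H\otimes_kS[z]$, and
\[
D_H=\begin{pmatrix}\alpha'&\gamma\\ \beta&\alpha\end{pmatrix}.
\]
The terms of \eqref{eq:transfer} with $m\geq1$ raise the degree in $H$, so their blocks are strictly upper triangular. They vanish modulo $\fm$, because modulo $\fm$ the map $\delta$ preserves $Q_H\subset\ker\eta$. The term with $m=0$ contributes nothing to $\alpha$, and it contributes the action of $y-z$ on homology to $\beta$. Thus $\alpha$ and $\beta+z$ are strictly upper triangular with entries in $\fm S[z]$.

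Since $\beta$ is triangular with diagonal entries $-z$, it is injective and its cokernel is a free $S$-module on $v_1,\ldots,v_h$. More precisely, the $S[z]$-span of $v_1,\ldots,v_j$ maps onto their $S$-span in $\coker\beta$ for each $j$. We identify $\coker\beta$ with $M$ and define $B$ to be multiplication by $z$. The bottom row of $D_H^2=-z^p$ reads
\[
\beta\alpha'+\alpha\beta=0,\qquad \beta\gamma+\alpha^2=-z^p.
\]
So $\alpha$ induces an endomorphism $A$ of $M$, and ii) holds. The maps $A$ and $B$ are induced by $\alpha$ and $\beta+z$, which gives i).

It remains to prove iii). Extend $A$ and $B$ to $P=M\otimes_SS[z]$ linearly over $S[z]$. The quotient map $P\to M$ sends $mz^i$ to $B^im$, so its kernel $\beta P$ equals $(B-z)P$. Both $\beta$ and $B-z$ are injective. Hence $\beta=(B-z)u$ for an automorphism $u$ of $P$. The maps $\alpha$ and $A$ induce the same endomorphism of $M$, so $\alpha=A+\beta\tau$ for some endomorphism $\tau$ of $P$. Put
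\[
\Phi=\begin{pmatrix}u&u\tau\\0&1\end{pmatrix}.
\qquad\text{Then}\qquad
\Phi D_H\Phi^{-1}=\begin{pmatrix}\alpha''&\gamma''\\ B-z&A\end{pmatrix}
\]
for some $\alpha''$ and $\gamma''$. This matrix squares to $-z^p$, so
\[
(B-z)(\alpha''+A)=0,\qquad (B-z)\gamma''=B^p-z^p=(B-z)^p.
\]
Therefore $\alpha''=-A$ and $\gamma''=(B-z)^{p-1}$. Setting $z=0$ shows that $E$ is conjugate to $D_H$ modulo $z$.
\end{proof}

\subsection{Complexes with small homology}

The complex $(M\oplus M,E)$ has rank $2h$. When $h$ is small compared to $p$, half of it suffices.

\begin{prop}\label{prop:small}
Suppose that $C$ has Euler characteristic zero and that $h\leq2p$. Then $(M,A)$ is an admissible complex.
\end{prop}
\begin{proof}
The even and odd parts $M_0$ and $M_1$ both have rank $h/2\leq p$, and $B$ is strictly upper triangular on each. So $B^p=0$ and $A^2=0$. Let $X\subset\Spec S$ be the support of the homology of $(M,A)$. We have to show that $X\subset\{\fm\}$. Suppose that $\fp\in X\cap U$.

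We first work over $\kappa(\fp)$, using Lemma \ref{lem:fibers}. There the homology of $(M,A)$ is non-zero. Its Euler characteristic vanishes, so it is non-zero in both parities. The nilpotent map $B$ then has a non-zero kernel and cokernel on this homology in each parity. Consequently the mapping cone of $B$, whose differential is
\[
E_0=\begin{pmatrix}-A&0\\B&A\end{pmatrix},
\]
has homology of dimension at least $4$. This means that $E_0$ has rank at most $h-2$. But $E$ is exact and has rank $h$, so $B^{p-1}$ has rank at least $2$. This is possible only if $h=2p$ and $B$ acts on each $M_i\otimes_S\kappa(\fp)$ by a single Jordan block of size $p$.

Let $b\in\fm$ be the top right entry of $B^{p-1}$ on $M_0$; all other entries are zero. We have just shown that $b$ lies in no prime of $X\cap U$. Thus $X\cap V(b)\subset\{\fm\}$, and $\dim X\leq1$ by Krull's principal ideal theorem. In particular $\fp$ is a minimal element of $X$ of height $n-1\geq2$, and the zero ideal is not in $X$.

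By Nakayama's lemma, each $(M_i)_\fp$ is free of rank one over $R=S_\fp[z]/(z^p)$, where $z$ acts as $B$. The two components of $A$ are then multiplication by elements $f=\sum_if_iz^i$ and $g=\sum_ig_iz^i$ of $R$. Set $f_p=g_p=1$, and let $s$ and $t$ be minimal with $f_s\neq0$ and $g_t\neq0$. For a prime $\fq\subset\fp$, the ranks of $f$ and $g$ over $\kappa(\fq)$ are at most $p-s$ and $p-t$. Both bounds are attained if and only if $f_sg_t\notin\fq S_\fp$.

Exactness over $\kappa(\fq)$ means that the two ranks add up to $p$. Taking $\fq=0$ gives $(p-s)+(p-t)=p$. Hence a prime $\fq\subset\fp$ lies in $X$ if and only if $f_sg_t\in\fq S_\fp$. So $\fp S_\fp$ is minimal over a principal ideal and has height at most one, a contradiction.
\end{proof}

We can now prove Theorem \ref{thm:linear} over any field of characteristic $p$.

\begin{thm}\label{thm:lineartext}
Let $k$ be a field of characteristic $p$ and let $G=(\Z/p)^n$ with $n\geq3$. Every non-acyclic perfect chain complex $C$ over $k[G]$ satisfies
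\begin{enumerate}[a)]
\item $h(C)\geq2n+2$,
\item $h(C)\geq\min\{2p+2,\,3n-1\}$, and
\item $h(C)\geq\min\{2p+2,\,16\}$ if $n=4$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{prop:pair}, the complex $(M\oplus M,E)$ is admissible for the basis
\[
(v_1,0),\ (0,v_1),\ \ldots,\ (v_h,0),\ (0,v_h).
\]
The first two elements are initial and have opposite parities. The last two are terminal and have opposite parities. Theorem \ref{thm:periodic} a) gives $2h\geq4n+4$, which is a).

The Euler characteristic of $C$ is divisible by $p^n$. If it is non-zero, then $h\geq p^n\geq2p+2$. If it is zero, then $h$ is even, so either $h\geq2p+2$ or $h\leq2p$. In the last case, Proposition \ref{prop:small} provides an admissible complex of rank $h$. Parts b) and c) now follow from the corresponding parts of Theorem \ref{thm:periodic}.
\end{proof}

\begin{cor}
Suppose that $n=3$, or that $n=4$ and $p\geq7$. Then the minimum of $h(C)$ over all non-acyclic perfect chain complexes over $k[G]$ is $2^n$.
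\end{cor}
\begin{proof}
The lower bound is part a) or c) of Theorem \ref{thm:lineartext}. It is attained by the cellular chains of the $n$-torus.
\end{proof}

\section{Tensor powers and the exponential bound}\label{sec:powers}

In this section we prove Theorem \ref{thm:exp}. Let $k$ be a field of characteristic $p$, let $G=(\Z/p)^n$ with $n\geq 1$, and let $C$ be a non-acyclic perfect chain complex over $k[G]$. After splitting off a contractible summand, we may assume that $C$ is minimal, that is, the entries of its differential lie in the augmentation ideal. Let $\mathcal B$ be a homogeneous $k[G]$-basis of $C$ and let $r=|\mathcal B|>0$.

Let $W=C^{\otimes p}$ be the tensor power over $k$. The group $G$ acts diagonally and the symmetric group $\Sigma=\Sigma_p$ permutes the factors, with Koszul signs. The two actions commute, so
\[
V=H^\bullet\bigl(\Hom_{k[G]}(W,k)\bigr)
\]
is a finite dimensional $k[\Sigma]$-module. Let $Z\subset\Sigma$ be generated by the cycle $\sigma=(1\,2\,\ldots\,p)$. For a finite dimensional $k[Z]$-module $N$, let $\nu(N)$ be the number of Jordan blocks of $\sigma$ of size less than $p$. Then $\nu(N)=\dim_kH^s(Z;N)$ for all $s>0$. We will estimate $\nu(V)$ from both sides.

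\subsection{The cyclic group}

If $X$ is a free $G$-space, the fixed set of $Z$ on $X^p/G$ consists of $p^n$ copies of $X/G$. The next result is an algebraic form of the Smith inequality for this action.

\begin{prop}\label{prop:smith}
We have $\nu(V)\geq p^nr$.
\end{prop}
\begin{proof}
Let $\Gamma=G\times Z$, and for $g\in G$ let $\Gamma_g$ be the subgroup generated by $(g,\sigma)$. We first check that restriction
\begin{equation}\label{eq:restriction}
H^s(\Gamma;k)\longrightarrow\bigoplus_{g\in G}H^s(\Gamma_g;k)
\end{equation}
is surjective for $s\geq2n(p-1)$. Let $u_1,\ldots,u_n,u\in H^1(\Gamma;\F_p)$ be the coordinate functions of $G\times Z$, with Bocksteins $t_1,\ldots,t_n,t$. For $g=(g_1,\ldots,g_n)$, the classes $t_i$ and $g_it$ have the same restriction to $\Gamma_g$. Hence
\[
\prod_{i=1}^n\bigl(t^{p-1}-(t_i-g_it)^{p-1}\bigr)
\]
restricts to $t^{n(p-1)}$ on $\Gamma_g$ and to zero on $\Gamma_{g'}$ for $g'\neq g$. The classes $t^j$ and $ut^j$ restrict to a basis of $H^\bullet(\Gamma_g;k)$, so surjectivity follows.

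The complex $W$ has a $k$-basis consisting of the tensors $a_1b_1\otimes\cdots\otimes a_pb_p$ with $a_i\in G$ and $b_i\in\mathcal B$. The group $\Gamma$ permutes the lines they span, and $G$ does so freely. The lines fixed by $\Gamma_g$ are the $G$-translates of those spanned by
\[
w_{b,g}=b\otimes gb\otimes\cdots\otimes g^{p-1}b,\qquad b\in\mathcal B.
\]
A group of order $p$ acts trivially on a line over $k$. So $W_m$ is the sum of a free $k[\Gamma]$-module and one copy of $k[\Gamma/\Gamma_g]$ for each pair $(b,g)$ with $p\deg b=m$. For $s>0$ we get
\begin{equation}\label{eq:shapiro}
\Ext^s_{k[\Gamma]}(W_m,k)\cong\bigoplus_{p\deg b=m}\ \bigoplus_{g\in G}H^s(\Gamma_g;k).
\end{equation}

Let $W^{\geq m}$ be the quotient of $W$ by its terms of degree less than $m$. Writing $[m]$ for a module placed in degree $m$, we have exact sequences
\begin{equation}\label{eq:filtration}
0\longrightarrow W_m[m]\longrightarrow W^{\geq m}\longrightarrow W^{\geq m+1}\longrightarrow0.
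\end{equation}
We claim that the induced map
\begin{equation}\label{eq:surjection}
\Ext^s_{k[\Gamma]}(W^{\geq m},k)\longrightarrow\Ext^{s-m}_{k[\Gamma]}(W_m,k)
\end{equation}
is surjective for all large $s$. For $b\in\mathcal B$ with $p\deg b=m$, let $f_b\colon C\to k[\deg b]$ be the $k[G]$-linear map that sends $b$ to $1$ and the rest of $\mathcal B$ to zero. It is a chain map by minimality. Its $p$th tensor power is a $\Gamma$-equivariant chain map $W^{\geq m}\to k[m]$. Up to an overall sign, it sends $w_{b,g}$ to $1$ for all $g$ and $w_{b',g}$ to $0$ for $b'\neq b$. Multiply it by a class $\zeta\in H^{s-m}(\Gamma;k)$. Under \eqref{eq:surjection} and \eqref{eq:shapiro}, the product maps to the family of restrictions of $\pm\zeta$ in the summand indexed by $b$. The claim follows from the surjectivity of \eqref{eq:restriction}.

The long exact sequences of \eqref{eq:filtration} therefore break up into short exact sequences in large degrees. Adding up dimensions gives
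\[
\dim_k\Ext^s_{k[\Gamma]}(W,k)=p^nr\qquad\text{for all large } s.
\]
Since $W$ is a bounded complex of free $k[G]$-modules, these groups are the hypercohomology groups of $Z$ with coefficients in $\Hom_{k[G]}(W,k)$. By the hypercohomology spectral sequence, their dimension is at most $\sum_j\dim_kH^{s-j}(Z;V^j)$. For large $s$ this sum equals $\nu(V)$.
\end{proof}

\subsection{The symmetric group}

The estimate $\nu(V)\leq\dim_kV$ would already lead to $h(C)^{p-1}\geq p^n$. The action of $\Sigma$ gives a better one. Let $\Sigma'=\Sigma_{p-1}$ be the stabilizer of $p$, and let $K\subset k^{p-1}$ be the $k[\Sigma']$-module of vectors with coordinate sum zero. The algebra $k[\Sigma']$ is semisimple, and $k^{p-1}\cong K\oplus k$.

\begin{lem}\label{lem:hooks}
Every finite dimensional $k[\Sigma]$-module $N$ satisfies
\[
\nu(N)\leq\dim_k\Hom_{k[\Sigma']}(\Lambda^\bullet K,N).
\]
\end{lem}
\begin{proof}
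The group $Z$ is a Sylow $p$-subgroup of $\Sigma$ of order $p$, and its normalizer is $Z\rtimes\F_p^\times$. By the stable element theorem \cite[Section III.10]{brown}, we have $H^s(\Sigma;N)=H^s(Z;N)^{\F_p^\times}$ for $s>0$. The cup product gives isomorphisms $H^{s+2}(Z;N)\cong H^s(Z;N)\otimes H^2(Z;k)$, and $H^2(Z;k)$ is a faithful character of $\F_p^\times$. Its powers run through all characters of $\F_p^\times$. Therefore
\begin{equation}\label{eq:period}
\sum_{s=1}^{2p-2}\dim_kH^s(\Sigma;N)=\dim_kH^1(Z;N)+\dim_kH^2(Z;N)=2\nu(N).
\end{equation}

Let $\Lambda^i$ be the $i$th exterior power of the permutation module $k^p$, with basis $e_1,\ldots,e_p$. It is induced from the character $\sgn\otimes1$ of $\Sigma_i\times\Sigma_{p-i}$. So it is projective for $0<i<p$, and $\Lambda^i\otimes\sgn\cong\Lambda^{p-i}$. Contraction $\partial$ with the coordinate sum gives an exact sequence
\[
0\longrightarrow\sgn\longrightarrow\Lambda^{p-1}\longrightarrow\cdots\longrightarrow\Lambda^1\longrightarrow k\longrightarrow0.
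\]
Splicing it alternately with its twist by $\sgn$ yields a projective resolution of $k$ of period $2p-2$. Each of $\Lambda^1,\ldots,\Lambda^{p-1}$ occurs twice in a period. By \eqref{eq:period},
\[
\nu(N)\leq\sum_{i=1}^{p-1}\dim_k\Hom_{k[\Sigma]}(\Lambda^i,N).
\]

It now suffices to show that for $0<i<p$ the $k[\Sigma']$-submodule $e_p\wedge\Lambda^{i-1}K$ generates $\Lambda^i$ over $k[\Sigma]$. For then $\Hom_{k[\Sigma]}(\Lambda^i,N)$ embeds into $\Hom_{k[\Sigma']}(\Lambda^{i-1}K,N)$. Let $J\subset\{1,\ldots,p\}$ have $i+1$ elements and let $e_J$ be the corresponding basis vector of $\Lambda^{i+1}$. For $a\in J$, define $f_a=\pm e_{J\setminus\{a\}}$ by $e_J=e_a\wedge f_a$. Then $\partial e_J=\sum_{a\in J}f_a$. The element
\[
f_a-\partial e_J=e_a\wedge\partial f_a
\]
lies in a $\Sigma$-translate of $e_p\wedge\Lambda^{i-1}K$. The sum of these elements over $a\in J$ is $-i\,\partial e_J$. As $i$ is invertible in $k$, the submodule generated by $e_p\wedge\Lambda^{i-1}K$ contains $\partial e_J$ and hence every $f_a$. These span $\Lambda^i$ as $J$ varies.
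\end{proof}

Combining the two estimates proves Theorem \ref{thm:exp} over any field of characteristic $p$.

\begin{thm}\label{thm:exptext}
Let $k$ be a field of characteristic $p$ and let $G=(\Z/p)^n$. Let $C$ be a non-acyclic perfect chain complex over $k[G]$ and let $h=h(C)$. Then $c_{p-1}(h)\geq2p^n$. Consequently
\[
h\geq p^{n/(p-1)}\qquad\text{and}\qquad h>\frac p{2e}\,p^{n/(p-1)}-\frac p2.
\]
\end{thm}
\begin{proof}
The complex $C$ has a filtration by subcomplexes with $r$ subquotients, each a copy of $k[G]$ in a single degree. Apply this filtration to the last tensor factor of $W$. We obtain a $\Sigma'$-equivariant filtration of $\Hom_{k[G]}(W,k)$ whose $r$ subquotients are shifts of
\[
\Hom_{k[G]}\bigl(C^{\otimes(p-1)}\otimes k[G],k\bigr)\cong\Hom_k\bigl(C^{\otimes(p-1)},k\bigr).
\]
The cohomology of this complex is $(H^*)^{\otimes(p-1)}$, where $H^*$ is the graded dual of $H_\bullet(C)$. The functor $\Hom_{k[\Sigma']}(\Lambda^\bullet K,-)$ is exact. So Proposition \ref{prop:smith}, Lemma \ref{lem:hooks} and the long exact sequences of the filtration give
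\[
p^nr\leq\nu(V)\leq\dim_k\Hom_{k[\Sigma']}(\Lambda^\bullet K,V)\leq r\dim_k\Hom_{k[\Sigma']}\bigl(\Lambda^\bullet K,(H^*)^{\otimes(p-1)}\bigr).
\]
We cancel $r$. Since $\Lambda^\bullet(k^{p-1})$ is the sum of two copies of $\Lambda^\bullet K$, we get
\begin{equation}\label{eq:count}
2p^n\leq\sum_{i=0}^{p-1}\dim_k\Hom_{k[\Sigma']}\bigl(\Lambda^i(k^{p-1}),(H^*)^{\otimes(p-1)}\bigr).
\end{equation}

By Frobenius reciprocity, the $i$th summand is the dimension of the sign part of $(H^*)^{\otimes i}$ times the dimension of the invariants of $(H^*)^{\otimes(p-1-i)}$. Let $h_0$ and $h_1$ be the dimensions of the even and odd parts of $H^*$. For tensor powers less than $p$, the dimensions of the sign parts and of the invariants are the coefficients of
\[
\frac{(1+t)^{h_0}}{(1-t)^{h_1}}\qquad\text{and}\qquad\frac{(1+t)^{h_1}}{(1-t)^{h_0}},
\]
respectively. The product of these series is $\bigl((1+t)/(1-t)\bigr)^h$. So the right-hand side of \eqref{eq:count} is $c_{p-1}(h)$.

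For the two consequences, write $c_m=c_m(h)$. We have $c_0=1$ and $c_1=2h$, and differentiating the generating function gives
\[
mc_m=2hc_{m-1}+(m-2)c_{m-2}\qquad\text{for } m\geq2.
\]
By induction $c_m\leq2h^m$, and so $h^{p-1}\geq p^n$. Counting lattice points by their absolute values and signs, and applying the inequality of arithmetic and geometric means, we also find
\[
c_m\leq2^m\binom{h+m-1}{m}\leq\frac{(2h+m-1)^m}{m!}.
\]
Take $m=p-1$ and use $m!\geq\bigl((m+1)/e\bigr)^m$. This gives $2h+p-2\geq(p/e)\,p^{n/(p-1)}$, which implies the last inequality.
\end{proof}

\begin{rem}
The recursion shows that $c_m(h)<2h^m$ for $m\geq3$ and $h\geq2$. So for $p\geq5$ the inequality $c_{p-1}(h)\geq2p^n$ is sharper than $h^{p-1}\geq p^n$. The leading term of $c_m(h)$ is $(2h)^m/m!$. As $n\to\infty$, the ratio of the two lower bounds for $h$ therefore tends to $\tfrac12\bigl(2(p-1)!\bigr)^{1/(p-1)}$, which is asymptotic to $p/(2e)$ for large $p$.
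\end{rem}

\end{document}
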